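# Resolution of singularities up to local complete intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every variety, in any dimension and any characteristic, has a projective birational model that is a local complete intersection, and in particular Gorenstein. The same holds for schemes of finite type over a Dedekind domain or a complete Noetherian local ring, and a given ideal can be made monomial at the same time. We deduce local uniformization by complete intersections for every valuation on every quasi-excellent domain.

## 1. Introduction

A Noetherian local ring is a *complete intersection* if its completion is the quotient of a regular local ring by a regular sequence. A scheme is *lci* if all its local rings are complete intersections. One has

$$\text{regular}\ \Rightarrow\ \text{lci}\ \Rightarrow\ \text{Gorenstein}\ \Rightarrow\ \text{Cohen–Macaulay}.$$

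How far to the left can a variety be moved by a proper birational modification?

### Previous results

Regular models exist in characteristic zero (Hironaka [Hi]) and in dimension at most three (Cossart–Piltant [CP]). In general they exist after an extension of the function field (de Jong [dJ]; for local versions, Gabber [ILO] and Temkin [Tem]).

Without a field extension, the best results in arbitrary dimension reach Cohen–Macaulay singularities. Faltings [Fa] began this programme, and Kawasaki [Ka] constructed Cohen–Macaulay modifications. Česnavičius [Če] constructed them for all quasi-excellent Noetherian schemes without changing the Cohen–Macaulay locus. MacBrough [MB] recently obtained normal Cohen–Macaulay modifications.

On the local side, Popescu [P1, P2] showed that certain valuation rings are filtered colimits of complete intersections. In characteristic $p$ he assumes that the ring is henselian or contains its residue field. In mixed characteristic he assumes that it is henselian and that its value group modulo $\mathbb Zv(p)$ has no $p$-torsion.

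To my knowledge, the existence of lci modifications, and even of Gorenstein ones, was open in dimension at least four in positive and mixed characteristic. There are announcements on full resolution [Hu, Ti]. As far as I know they are unconfirmed, and they are not used here.

### New results

**Theorem A.** *Let $\Lambda$ be a field, a Dedekind domain, or a complete Noetherian local ring. Let $X$ be an integral separated $\Lambda$-scheme of finite type, and $\mathcal I\subset\mathcal O_X$ a nonzero coherent ideal. There are a projective birational morphism $\pi\colon X'\to X$ and finitely many effective Cartier divisors $D_i\subset X'$ such that:*

1. *$X'$ is integral and lci, hence Gorenstein;*
2. *at each point, local equations of the $D_i$ through that point form a regular sequence;*
3. *$\mathcal I\mathcal O_{X'}$ is locally generated by a monomial in these equations, and $\pi$ is an open immersion outside $\bigcup D_i$.*

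**Theorem B.** *Let $R$ be a quasi-excellent domain and $V\supset R$ a valuation ring of its fraction field. Every finite subset of $V$ lies in a finitely generated $R$-subalgebra of $V$ whose localization at the centre of $V$ is a complete intersection.*

Applying Theorem B to finitely generated subrings gives the following.

**Corollary C.** *Every valuation ring is a filtered union of complete intersection local rings essentially of finite type over $\mathbb Z$.*

We do not claim that $X'$ is normal, or that $\pi$ is an isomorphism over the whole regular locus. The advance over [Ka, Če, MB] is the passage from Cohen–Macaulay to lci singularities.

### Method

The starting point is an idea that Cutkosky, Kuhlmann and Rzepka use to compute Kähler differentials [CKR, §3.1]. For a defect extension $K(x)/K$ of prime degree, the valuation ring of $K(x)$ is the union of the rings $\mathcal O_K[t_c(x-c)]$, where $c,t_c\in K$ and $v(t_c)=-v(x-c)$. These rings form a chain: among finitely many approximations $x-c$, the one of largest value accounts for all the others. Each ring is a hypersurface over $\mathcal O_K$. This suggests that the defect is no obstacle to complete intersections.

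We make this choice of a best approximation in every degree, inside a finite set of polynomials closed under Euclidean division. The main point is that **one finite set works for all valuations at once**. So there are no local models to patch.

The selected polynomials are a finite analogue of the key polynomials of Mac Lane and Vaquié. Closing under division is familiar from Cohen–Hörmander quantifier elimination. Using the polynomials as torus coordinates follows Teissier [Tei] and Tevelev [Tev].

### Standard facts

The following hold for Noetherian local rings.

- **(F1)** Regular sequences may be permuted. A sequence generating the same ideal as a regular sequence of the same length is regular [Ma, §16].
- **(F2)** Let $O\to O'$ be flat and local. A sequence $f$ in the maximal ideal of $O'$ that is regular on the closed fibre is regular on $O'$, and $O'/(f)$ is flat over $O$ [Ma, Corollary to 22.5].
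- **(F3)** If $f$ is a regular sequence, $O$ is a complete intersection if and only if $O/(f)$ is [BH, 2.3.4]. A flat local extension of a complete intersection with regular closed fibre is a complete intersection [Av].

## 2. Presentations adapted to all valuations

Let $K\subset L$ be fields, $G\subset K^\times$ a subgroup containing $-1$, and $q=(q_1,\dots,q_N)\in(L^\times)^N$.

A *term* is a Laurent monomial $\mu=cT_1^{a_1}\cdots T_N^{a_N}$ with $c\in G$. An *expression* is a finite list of terms, written as a sum. We add expressions by concatenation and never cancel terms. An expression $F$ defines a Laurent polynomial and an element $F(q)\in L$.

Given a valuation $v$ of $L$, the *weight* of $F$ is

$$w(F)=\min\{v(\mu(q)):\mu\text{ a term of }F\}.$$

The empty expression has weight $\infty$. Always $w(F)\le v(F(q))$, and we call $F$ *exact* if equality holds.

A finite set $\mathcal F$ of expressions is *adapted to $v$* if one can order the variables, and assign distinct variables $T_F$ to the $F\in\mathcal F$, so that

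$$F=\sum_a C_aT_F^a+H,\qquad w(H)>w(F),\tag{1}$$

where each $C_a$ is an exact expression in the variables preceding $T_F$.

**Proposition 2.1.** *Let $L=K(x_1,\dots,x_n)$ and let $E\subset L^\times$ be finite. There are a finitely generated group $G$, a tuple $q$, and finitely many finite sets of expressions, called systems, with these properties.*

*(a) Every element of $E$ equals $\mu(q)$ for some term $\mu$.*

*(b) Let $R\subset K$ be a subring containing $G$. Each system generates the kernel of $R[T^{\pm1}]\to L$, $T\mapsto q$. The image is $R[x_1,\dots,x_n][1/h]$ for some nonzero $h\in R[x_1,\dots,x_n]$.*

*(c) For every valuation $v$ of $L$, some system is adapted to $v$.*

*Proof.* We use induction on $n$. For $n=0$, let $G$ be generated by $E$ and $-1$, and take no variables and the empty system.

For $n>0$, put $K'=K(x_1,\dots,x_{n-1})$ and $x=x_n$. If $x\in K'$, apply the induction hypothesis, adding $x$ to $E$ if $x\neq0$. So assume $d=[L:K']\in\{2,3,\dots,\infty\}$. If $d<\infty$, let $g\in K'[Z]$ be the minimal polynomial of $x$. If $d=\infty$, omit all references to $g$ below.

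**Step 1: the variables.** Write each element of $E$ as a quotient of values at $x$ of polynomials in $K'[Z]$ of degree less than $d$. Let $\mathcal S$ consist of $Z$ and the monic scalar multiples of the nonconstant polynomials used.

For $Q$ monic and nonconstant, every polynomial $f$ has a $Q$-adic expansion $f=\sum f_aQ^a$ with $\deg f_a<\deg Q$. We enlarge $\mathcal S$ to a finite set of monic nonconstant polynomials of degree less than $d$ satisfying:

> $(*)$ If $Q\in\mathcal S$ and $f\in\mathcal S\cup\{g\}$, every coefficient $f_a$ is a scalar multiple of a member of $\mathcal S\cup\{1\}$.

To do this, run through the degrees $e$ in decreasing order. At stage $e$, consider all pairs with $\deg Q=e\le\deg f$, and add the monic multiples of the nonconstant $f_a$. The new polynomials have degree less than $e$, so the process ends and gives $(*)$.

Let $E'\subset K'^\times$ consist of the leading coefficients of the initial polynomials and of all nonzero $f_a$ in $(*)$. Taking $Q=Z$ shows that $E'$ contains every nonzero coefficient of every member of $\mathcal S\cup\{g\}$.

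Apply the induction hypothesis to $K'$ and $E'$. It gives $G$, *old* variables with values $q'$, and *old* systems. For each $c\in E'$, fix an old term $[c]$ with value $c$. Add a variable $T_f$ with value $f(x)\neq0$ for each $f\in\mathcal S$. Then (a) holds. Nothing so far depends on a valuation.

**Step 2: best approximations.** Fix $v$. Say that an expression *represents* a polynomial if its exponents in the new variables are nonnegative and it becomes that polynomial when we substitute $q'$ for the old variables and $f$ for each $T_f$.

We construct a *chain* $Q_0,\dots,Q_r\in\mathcal S$ with $1=\deg Q_0<\dots<\deg Q_r$, and for each $f\in\mathcal S$ an exact expression $\langle f\rangle$ representing $f$. This expression will involve only old variables and those $T_{Q_i}$ with $\deg Q_i\le\deg f$. We extend the notation to the coefficients in $(*)$ by setting $\langle1\rangle=1$, $\langle cf\rangle=[c]\langle f\rangle$ for $c\ne 1$, and letting $\langle0\rangle$ be empty. These expressions are exact as well.

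Run through the degrees $e$ occurring in $\mathcal S$ in increasing order. Choose $Q\in\mathcal S$ of degree $e$ with $v(Q(x))$ maximal. If $e=1$, put $Q_0=Q$ and $\langle Q\rangle=T_Q$. If $e>1$, let $Q_i$ be the last chain member so far, expand $Q=\sum f_aQ_i^a$, and form

$$B=\sum_a\langle f_a\rangle T_{Q_i}^a.\tag{2}$$

This expression represents $Q$. There are two cases.

- If $B$ is exact, put $\langle Q\rangle=B$.
- Otherwise $w(B)<v(Q(x))$. Put $Q_{i+1}=Q$, $B_i=B$ and $\langle Q\rangle=T_Q$.

Let $f\in\mathcal S$ be another polynomial of degree $e$. Then $f-Q$ is a $Q$-adic coefficient of $f$, so we may put

$$\langle f\rangle=\langle Q\rangle+\langle f-Q\rangle.$$

By the choice of $Q$, we have $v(Q(x))\ge v(f(x))$, and hence also $v((f-Q)(x))\ge v(f(x))$. So $\langle f\rangle$ is exact.

Finally, if $d<\infty$, define $B_r$ as in (2) from the $Q_r$-adic expansion of $g$.

**Step 3: the systems.** Take an old system adapted to $v|_{K'}$, and add the following expressions.

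| Expression $F$ | Range | $T_F$ | $H$ |
|---|---|---|---|
| $B_i-T_{Q_{i+1}}$ | $0\le i<r$ | $T_{Q_i}$ | $-T_{Q_{i+1}}$ |
| $B_r$ | if $d<\infty$ | $T_{Q_r}$ | empty |
| $T_f-\langle f\rangle$ | $f\in\mathcal S$ not in the chain | $T_f$ | empty |

Put the old variables first, in their given order, then $T_{Q_0},\dots,T_{Q_r}$, then the rest. In (2) we have $\deg f_a<\deg Q_i$, so $\langle f_a\rangle$ involves only variables preceding $T_{Q_i}$. Thus the system is adapted to $v$.

The system is determined by the old system, the choice of $Q$ in each degree, and the list of those $Q$ that join the chain. So only finitely many systems arise as $v$ varies. This proves (c).

For (b), the quotient of the old Laurent polynomial ring by the old system is $R'=R[q'^{\pm1}]\subset K'$. It contains $E'$, so $\mathcal S\cup\{g\}\subset R'[Z]$. In $R'[T_f:f\in\mathcal S]$, the relations in the first and third rows successively eliminate all variables except $T_{Q_0}$. As $Q_0$ is monic of degree one, $T_f\mapsto f$ identifies the quotient with $R'[Z]$.

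If $d<\infty$, the relation $B_r$ becomes $g$, and $R'[Z]/(g)$ embeds in $L$ because $g$ is monic. In either case, inverting the $T_f$ gives the subring $R'[x][1/\prod_{f\in\mathcal S}f(x)]$ of $L$. This proves (b). ∎

## 3. Elementary blow-ups

A *pair* $(Y,D)$ is an integral Noetherian lci scheme with a finite family of effective Cartier divisors $D_i$ satisfying condition 2 of Theorem A. Its *interior* is $Y^\circ=Y\setminus\bigcup D_i$. Local equations $z=(z_1,\dots,z_k)$ of the $D_i$ through a point $y$ are *boundary equations* at $y$. A rational function is *monomial* if its Cartier divisor is an integer combination of the $D_i$.

By (F1), each $z_j$ is a nonzerodivisor modulo $z_i$ for $i\ne j$. Hence a Laurent monomial $z^\alpha$ lies in $\mathcal O_{Y,y}$ only if $\alpha\ge0$, and is a unit only if $\alpha=0$.

An *elementary blow-up* is the blow-up of some $D_i\cap D_j$ with $i\ne j$. Its divisors are the exceptional divisor $D_{\rm new}$, the pull-backs of $D_i$ and $D_j$ each minus $D_{\rm new}$, and the pull-backs of the other $D_l$. The next lemma is the algorithm of Goward [Go], as extended by Harris [Ha]. We include the proof.

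**Lemma 3.1.** *(a) An elementary blow-up of a pair is a pair with the same interior.*

*(b) Given finitely many integer combinations of the $D_i$, there is a sequence of elementary blow-ups after which each pull-back is, near each point, effective or the negative of an effective divisor.*

*Proof.* (a) Let $y'$ lie over $y\in D_i\cap D_j$. After possibly exchanging $i$ and $j$, the ring $\mathcal O_{y'}$ is a localization of $\mathcal O_y[\zeta]/(z_i-\zeta z_j)$. Replacing $z_i$ by $z_i-\zeta z_j$ does not change the ideal $(z)$ of $\mathcal O_y[\zeta]$. By (F1) and (F3), $\mathcal O_{y'}$ is a complete intersection in which $(z_l)_{l\ne i}$ is a regular sequence. Moreover,

$$\mathcal O_{y'}/(z_l:l\ne i)\ \text{ is a localization of the polynomial ring }\ (\mathcal O_y/(z))[\zeta].\tag{3}$$

The boundary equations at $y'$ are the $z_l$ with $l\neq i$, together with $\zeta=z_i/z_j$ if it vanishes at $y'$. They form a regular sequence.

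(b) The conclusion persists under further blow-ups, so it suffices to treat one divisor $\sum a_iD_i$. Call $\{i,j\}$ *bad* if $D_i\cap D_j\ne\emptyset$ and $a_ia_j<0$. Its *type* is $(\max(|a_i|,|a_j|),\min(|a_i|,|a_j|))$.

Blow up a bad $\{i,j\}$ of lexicographically largest type $(\alpha,\beta)$. By symmetry assume $a_i=\alpha$ and $a_j=-\beta$. The transforms of $D_i$ and $D_j$ are disjoint, and $D_{\rm new}$ has coefficient $\alpha-\beta$.

A new bad set must consist of $D_{\rm new}$ and the transform of some $D_l$ that meets $D_i$, with $\alpha>\beta$ and $a_l<0$. Then $\{i,l\}$ was bad, so $|a_l|\le\beta$ by maximality. The new type therefore has first entry less than $\alpha$. So either the largest type drops, or the number of bad sets of that type drops. Eventually no bad set remains. ∎

Let $(S,\Delta)$ be a pair. Make $S\times(\mathbb P^1)^N$ a pair using the pull-backs of the $\Delta_i$ and the divisors $T_j=0$ and $T_j=\infty$.

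**Lemma 3.2.** *Let $Y$ be obtained from $S\times(\mathbb P^1)^N$ by elementary blow-ups. Let $y\in Y$ have image $s\in S$, and let $t$ be boundary equations at $s$. Let $M$ be the multiplicative group freely generated by the $t_i$ and $T_j$. Then $M$ has a basis $(z,u)$ such that:*

- *$z$ is a tuple of boundary equations at $y$, and the $u_i$ are units at $y$;*
- *$\mathcal O_{Y,y}/(z)$ is a localization of the Laurent polynomial ring $(\mathcal O_{S,s}/(t))[u^{\pm1}]$.*

*Proof.* Before any blow-up, let $z$ consist of $t$ and those $T_j^{\pm1}$ that vanish at $y$, and let $u$ consist of the other $T_j$. After a blow-up as in (3), replace $z_i$ by $\zeta$. Count $\zeta$ among the $z$ if it vanishes at $y'$, and among the $u$ otherwise. ∎

## 4. The main construction

Call a Noetherian domain $A$ *good* if, for every finite $E\subset\operatorname{Frac}(A)^\times$, there are a pair $(S,\Delta)$ and a projective birational morphism $S\to\operatorname{Spec}A$ that is an open immersion on $S^\circ$ and makes all elements of $E$ monomial.

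**Proposition 4.1.** *Let $A$ be good. Let $X$ be integral, separated, of finite type and dominant over $A$, with function field $L$. Let $E\subset L^\times$ be finite. There are a pair $(X',D)$ and a projective birational morphism $X'\to X$ such that:*

- *$X'^\circ\to X$ is an open immersion;*
- *all elements of $E$ are monomial;*
- *for $e,e'\in E$, at each point of $X'$ one of $e/e'$ and $e'/e$ is regular.*

*In particular, a domain finitely generated over a good subring is good.*

*Proof.* **Step 1: construction.** Let $K=\operatorname{Frac}A$. Choose a nonempty affine open $\operatorname{Spec}A[x_1,\dots,x_n]\subset X$, equal to $X$ if $X$ is affine. By Chow's lemma, there is a projective birational morphism $X_1\to X$ with $X_1$ an integral locally closed subscheme of some $\mathbb P^m_A$. Write its generic point as $[e_0:\dots:e_m]$ with $e_i\in L$, and add the nonzero $e_i$ to $E$.

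Apply Proposition 2.1. Since $A$ is good and $G$ is finitely generated, we may choose $(S,\Delta)$ on which all of $G$ is monomial. Every term is then a monomial function on $S\times(\mathbb P^1)^N$.

Let $\mathcal T$ be the finite set consisting of all terms of all systems, together with one term with value $e$ for each $e\in E$. By Lemma 3.1, elementary blow-ups give a pair $Y$ with $Y^\circ=S^\circ\times\mathbb G_m^N$ such that

$$\mu/\mu'\in\mathcal O_{Y,y}\ \text{ or }\ \mu'/\mu\in\mathcal O_{Y,y}\qquad\text{for all }\mu,\mu'\in\mathcal T,\ y\in Y.\tag{4}$$

For every nonempty affine open $\operatorname{Spec}R\subset S^\circ$ we have $G\subset R$. The schemes $\operatorname{Spec}R[q^{\pm1}]$ glue to an integral closed subscheme $U\subset Y^\circ$. By Proposition 2.1(b), $U$ is cut out by any one system. Since $S^\circ$ is open in $\operatorname{Spec}A$, the same statement identifies $U$ with an open subscheme of $X$. Let $W$ be the scheme-theoretic closure of $U$ in $Y$. It is integral and projective over $A$.

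> **Claim.** Let $y\in W$, let $P=\mathcal O_{Y,y}$, and let $z$ be boundary equations at $y$. The ideal of $W$ in $P$ is generated by a sequence $f$ such that $(z,f)$ is regular.

Assume the claim. By (F1) and (F3), the restricted divisors make $W$ a pair with interior $U$. The elements of $E$ are restrictions of terms in $\mathcal T$. So they are monomial and satisfy the divisibility condition. In particular, $[e_0:\dots:e_m]$ defines a projective birational morphism from $W$ to the closure of $X_1$. The preimage $X'$ of $X_1$ has all the required properties.

**Step 2: the equations at $y$.** We now prove the claim. Choose a valuation $v$ of $L$ whose ring $\mathcal O_v$ dominates $\mathcal O_{W,y}$. The resulting homomorphism $\rho\colon P\to\mathcal O_v$ is local. It sends any Laurent polynomial lying in $P$ to its value at $q$. Choose a system $\mathcal F$ adapted to $v$, and number the variables $T_1,\dots,T_N$ in the corresponding order.

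Take $s,t,M,z,u$ as in Lemma 3.2. Let $M^0\subset M$ be generated by $u$, and let $\kappa$ be the residue field of $s$. Then

$$\Phi=P/(z,\mathfrak m_s)$$

is the localization of the group ring $\kappa[M^0]$ at a prime $\mathfrak p$.

Every term is a unit of $\mathcal O_{S,s}$ times an element of $M$. So a term lying in $P$ belongs to $\mathcal O_{S,s}^\times M^0$ if it is a unit, and to the ideal $(z)$ otherwise. Since $\rho$ is local, the first case occurs exactly when the term has weight zero.

Let $F\in\mathcal F$, written as in (1), with $T_F=T_j$. By (4), $F$ has a term $\mu_F$ such that $\mu/\mu_F\in P$ for all terms $\mu$ of $F$. Then $\mu_F$ has weight $w(F)$, so it is a term of $C_aT_j^a$ for some $a$. Put

$$f_F=F/\mu_F\in P,$$

and let $\varphi_F$ be its image in $\Phi$.

Define $M_j=M^0\cap\langle t,T_1,\dots,T_j\rangle$ for $0\le j\le N$. The terms of $H/\mu_F$ have positive weight, so they vanish in $\Phi$. Hence $\varphi_F\in\kappa[M_j]$. The part $\psi_F$ of $\varphi_F$ supported on $M_{j-1}$ is the image of $C_aT_j^a/\mu_F$.

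Because $C_a$ is exact, $\rho(C_aT_j^a/\mu_F)$ has value zero. On the other hand, $\rho(f_F)=0$. Thus

$$\varphi_F\in\mathfrak p,\qquad\psi_F\notin\mathfrak p.\tag{5}$$

**Step 3: the $\varphi_F$ form a regular sequence.** Let $\Phi_j$ be the localization of $\kappa[M_j]$ at the contraction of $\mathfrak p$. It is a regular local ring, with maximal ideal $\mathfrak n_j$ and residue field $\kappa_j$, and $\Phi_N=\Phi$.

The exponent of $T_j$ embeds $M_j/M_{j-1}$ in $\mathbb Z$. So either $M_j=M_{j-1}$, or $M_j=M_{j-1}\times\theta_j^{\mathbb Z}$ for some $\theta_j$. In the second case $\Phi_j$ is flat over $\Phi_{j-1}$. Its closed fibre $\Phi_j/\mathfrak n_{j-1}\Phi_j$ is a localization of $\kappa_{j-1}[\theta_j^{\pm1}]$, hence a field or a discrete valuation ring.

Start with a regular system of parameters of $\Phi_0$, and append a lift of a uniformizer whenever a discrete valuation ring occurs. This gives a regular system of parameters $p_1,\dots,p_l$ of $\Phi$.

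Suppose $T_j=T_F$. By (5), $M_j\ne M_{j-1}$, and the image of $\varphi_F$ in $\kappa_{j-1}[\theta_j^{\pm1}]$ has nonzero constant term. So $\varphi_F$ is a nonzero nonunit in $\Phi_j/\mathfrak n_{j-1}\Phi_j$. Consequently

$$\varphi_F\equiv(\text{unit})\cdot p_{i}^{\,n_F}\pmod{(p_1,\dots,p_{i-1})},\qquad n_F\ge1,\tag{6}$$

where the indices $i=i(F)$ are distinct for distinct $F$. The $\varphi_F$, together with the $p_i$ at the unused indices, therefore form a system of parameters of the regular ring $\Phi$. Hence they form a regular sequence.

**Step 4: conclusion.** Put $f=(f_F)_{F\in\mathcal F}$. By Lemma 3.2, $P/(z)$ is flat over $\mathcal O_{S,s}/(t)$ with closed fibre $\Phi$. By (F2), $f$ is regular on $P/(z)$, and

$$P/(z,f)\ \text{ is flat over }\ \mathcal O_{S,s}/(t),\ \text{ with closed fibre }\ \Phi/(\varphi_F:F\in\mathcal F).\tag{7}$$

So $(z,f)$ is a regular sequence. By (F1), the product $z_1\cdots z_k$ is a nonzerodivisor on $P/(f)$.

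The preimage of $Y^\circ$ in $\operatorname{Spec}P$ is $\operatorname{Spec}P[1/z_1\cdots z_k]$, and there $f$ generates the ideal of $U$. The ideal of the closure $W$ is therefore

$$P\cap(f)P[1/z_1\cdots z_k]=(f).$$

This proves the claim. ∎

## 5. Proof of Theorem A

Fields and Dedekind domains are good: take $S=\operatorname{Spec}A$, with the finitely many zeros and poles of $E$ as boundary.

**Lemma 5.1.** *Every complete Noetherian local domain is good.*

*Proof.* By Cohen's structure theorem, such a ring is finite over a subring $A_n=C[[x_1,\dots,x_n]]$, where $C$ is a field or a complete discrete valuation ring. By Proposition 4.1 it suffices to treat $A_n$. We use induction on $n$, the case $n=0$ being known.

We must make finitely many nonzero elements of $A_n$ monomial. If $C$ is not a field, factor out powers of its uniformizer. After a substitution $x_i\mapsto x_i+x_n^{m_i}$ for $i<n$, Weierstrass preparation then writes each of our elements as a unit times an element of $B=A_{n-1}[x_n]$.

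The ring $B$ is good by induction and Proposition 4.1. Choose $(S,\Delta)$ over $B$ making these elements of $B$ monomial, and put $S'=S\times_BA_n$.

The ring $A_n$ is the completion of the excellent ring $B$ at a maximal ideal. Hence $S'\to S$ is flat with regular fibres. So $S'$ is lci by (F3), and boundary equations remain regular sequences. By flatness, the preimage of $S^\circ$ is schematically dense in $S'$. It is a nonempty open subscheme of $\operatorname{Spec}A_n$. Thus $S'$ is integral, projective and birational over $A_n$, and it is the required pair. ∎

*Proof of Theorem A.* The image $A$ of $\Lambda$ in the function field of $X$ is a field, a Dedekind domain or a complete local domain. So it is good. Apply Proposition 4.1, with $E$ consisting of nonzero generators of $\mathcal I$ on the members of a finite affine cover of $X$. At each point of $X'$, the relevant generators are monomial and one of them divides the others. ∎

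**Remark.** Over a field, $Y$ is a smooth projective toric variety. So every variety has a dense open subset, closed in a torus, whose closure in such a $Y$ is lci and meets each orbit in an lci scheme of the expected codimension, or not at all. Tevelev's conjecture on schön open subsets [Tev] asks for this with "smooth" in place of "lci". Luxton and Qu [LQ] proved that conjecture in characteristic zero. Our argument makes no attempt to lower the exponents $n_F$ in (6), which is why it stops short of smoothness.

## 6. Proof of Theorem B

We reduce to rank one, following the pattern of Novacoski and Spivakovsky [NS], and then pass to the completion. For this we need the special shape (6) of our equations.

### Triangular rings

Call a Noetherian local ring $O$ *triangular* if its maximal ideal has generators $x_1,\dots,x_d,y_1,\dots,y_c$, with $x$ a regular sequence, and there are integers $n_j\ge1$ such that

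$$y_j^{n_j}\in(x,y_1,\dots,y_{j-1}),\qquad\operatorname{length}O/(x)=n_1\cdots n_c.\tag{8}$$

We call $(x;y)$ a *frame*. Regular local rings are triangular, with $c=0$.

**Lemma 6.1.**

*(a) The quotient of a regular local ring by equations of the form (6) is triangular.*

*(b) Triangular rings are complete intersections.*

*(c) If $O\to O'$ is flat and local, with $O$ and the closed fibre triangular, then $O'$ is triangular.*

*(d) If $z$ is a regular sequence and $O/(z)$ is triangular, so is $O$.*

*(e) $O$ is triangular if and only if $\widehat O$ is.*

*Proof.* (a) Index the equations by $i=i(F)$, and put $\varphi_i=p_i$ and $n_i=1$ at the unused indices. The ring $\Phi/(\varphi_2,\dots,\varphi_l)$ is Cohen–Macaulay of dimension one. So

$$\operatorname{length}\Phi/(\varphi_1,\dots,\varphi_l)=n_1\cdot\operatorname{length}\Phi/(p_1,\varphi_2,\dots,\varphi_l).$$

By induction this length is $\prod n_i$. Take the unused $p_i$ as $x$ and the others as $y$.

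(b) By (F3) we may assume $d=0$. By Cohen's theorem, $O$ is a quotient of a regular local ring $\Phi$ with a regular system of parameters $Y$ mapping to $y$. (If $O$ contains no field, take $\Phi=C[[Y]]/(p-\sum a_jY_j)$ with $C$ a Cohen ring and suitable $a_j$.) Lift the relations (8) to elements of the kernel. By the computation in (a), the quotient they define has the same length as $O$. So it equals $O$.

(c) Let $(x;y)$ be a frame of $O$, and let $(x';y')$ lift a frame of the fibre. By (F2), $(x',x)$ is regular and $O'/(x,x')$ is flat over $O/(x)$. So lengths multiply, and $(x,x';y,y')$ is a frame.

(d) Lift a frame and add $z$ to $x$.

(e) One direction follows from (c). Conversely, approximate a frame of $\widehat O$ by elements of $O$ modulo the open ideal $\widehat{\mathfrak m}\cdot(x)$. This preserves the ideal $(x)$ and the conditions (8). By (F1) and faithful flatness, we obtain a frame of $O$. ∎

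**Lemma 6.2.** *Let $\mathfrak p$ be a prime of a Noetherian local ring $O$, with $O/\mathfrak p$ triangular. Suppose that $\mathfrak p$ is generated by elements $(x;y)$ forming a frame of $O_{\mathfrak p}$, and that the ideal memberships in (8) hold in $O$. Then $O$ is triangular.*

*Proof.* Filter successively by powers of $y_1,\dots,y_c$. This gives a filtration of $O/(x)$ with $\prod n_j$ factors, each a quotient of $O/\mathfrak p$. The length at $\mathfrak p$ is $\prod n_j$, so every factor is isomorphic to $O/\mathfrak p$.

In particular, $O/(x)$ embeds in its localization at $\mathfrak p$. The surjection $(O/(x))[X_1,\dots,X_d]\to\operatorname{gr}_{(x)}O$ is an isomorphism at $\mathfrak p$, so it is injective. Hence $x$ is a regular sequence [Ma, 16.2–16.3].

Lift a frame $(x';y')$ of $O/\mathfrak p$. The filtration shows that $x'$ is regular on $O/(x)$ and that $O/(x,x')$ has length $\prod n_j\cdot\operatorname{length}O/(\mathfrak p,x')$. So $(x,x';y,y')$ is a frame. ∎

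**Lemma 6.3.** *Let $A$ be a complete Noetherian local domain. The pairs over $\operatorname{Spec}A$ constructed in §§4–5, and their elementary blow-ups, have the following property. If $O$ is the local ring at a point with boundary equations $z$, then $O/(z)$ is triangular and $O[1/z_1\cdots z_k]$ is a ring of fractions of $A$.*

*Proof.* We follow both assertions through the construction, in which all the schemes being modified are affine. They hold for fields and Dedekind domains.

Elementary blow-ups preserve the first assertion by (3) and Lemma 6.1(c). They preserve the second because $\mathcal O_{y'}$ is a localization of $\mathcal O_y[z_i/z_j]$. The base change in Lemma 5.1 preserves the first by Lemma 6.1(c), and the second because rings of fractions commute with base change.

In Proposition 4.1, the first assertion passes from $S$ to $X'$ by (7) and Lemma 6.1(a),(c). For the second, put $R=\mathcal O_{S,s}[1/\prod t_i]$. Then $P[1/z_1\cdots z_k]$ is a ring of fractions of $R[T^{\pm1}]$, and we apply Proposition 2.1(b). ∎

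Now let $R\subset V$ be as in Theorem B, with valuation $v$. A *model* of $R$ is the localization, at the centre of $V$, of a finitely generated $R$-subalgebra of $V$. Models are quasi-excellent, and a model of a model is a model. So we may assume that $(R,\mathfrak m)$ is local, is dominated by $V$, and contains the given finite set.

By Lemma 6.1(b), it suffices to find a triangular model. The rank of $V$ is at most $\dim R$ [Ab], and we use induction on it. In rank zero, $R$ is a field.

### Rank one

The inclusion $R\subset V$ extends to a map of completions $\widehat R\to\widehat V$. Its kernel $\mathfrak h$ is a prime with $\mathfrak h\cap R=0$. So $\widehat R_{\mathfrak h}$ is regular, being a local ring of the generic formal fibre. Choose a tuple $\xi$ in $\mathfrak h$ that is a regular system of parameters of $\widehat R_{\mathfrak h}$. Choose $\sigma\in\widehat R\setminus\mathfrak h$ that kills the kernel of $\widehat R\to\widehat R_{\mathfrak h}$ and satisfies $\sigma\mathfrak h\subset(\xi)$.

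The complete local domain $A=\widehat R/\mathfrak h\subset\widehat V$ carries the rank one valuation $v$. Apply Proposition 4.1 to $\operatorname{Spec}A$, with $E$ consisting of $\sigma$ and nonzero generators of $\mathfrak m$. Let $\tau$ be a generator of least value. Let $O$ be the local ring at the centre of $v$, with boundary equations $z$.

Choose $n$ with $nv(\tau)>v(z_1\cdots z_k)$, and apply Lemma 3.1(b) to $n\operatorname{div}\tau-\sum D_i$. Replace $O$ by the local ring at the new centre. Every boundary equation now divides $\tau^n$. With Lemmas 6.3 and 6.1(d), we obtain:

- $O$ is triangular, and $\mathfrak mO=\tau O$;
- $O[1/\tau]$ is a ring of fractions of $A$ in which $\sigma$ is invertible.

Thus $O$ is a localization of $A[b_1/g,\dots,b_r/g]$, for elements $b_i,g\in\widehat R$ with $g$ invertible in $O[1/\tau]$. Multiplying them all by $\sigma$, we may assume that $\sigma$ divides $g$. Since $g$ divides a power of $\tau$ in $O$, we may add generators of a high power of $\mathfrak m$ to the $b_i$. Then $I=(g,b_1,\dots,b_r)$ is an open ideal of $\widehat R$.

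Put $R_1=\widehat R[I/g]\subset\widehat R[1/g]\subset\widehat R_{\mathfrak h}$ and $\mathfrak h_1=R_1\cap\mathfrak h\widehat R_{\mathfrak h}$. After inverting $g$, the ideal $\mathfrak h_1$ is generated by $\xi$. So $g^e\mathfrak h_1\subset(\xi)R_1$ for some $e\ge1$. Put

$$R_2=R_1[\xi/g^e]=\widehat R[J/g^e],\qquad J=I^e+(\xi).$$

Then $R_2/(\xi/g^e)=R_1/\mathfrak h_1=A[I/g]$. Let $O_2$ be the localization of $R_2$ at the centre of $\widehat V$. Its prime $(\xi/g^e)$ has quotient $O$ and localization $\widehat R_{\mathfrak h}$. By Lemma 6.2, $O_2$ is triangular.

Since $J$ is open, $J=J_0\widehat R$ with $J_0=J\cap R$. By flatness, the blow-up of $J$ is the base change of the blow-up of $J_0$. The two blow-ups agree modulo every power of $\mathfrak m$. So $O_2$ has the same completion as the local ring of the blow-up of $J_0$ at the centre of $V$. By Lemma 6.1(e), that local ring is a triangular model of $R$.

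### Higher rank

Choose a nonzero nonmaximal prime $\mathfrak P\subset V$, and write $\mathfrak p$ for its contraction to the current model.

By induction, $R$ has a triangular model for $V_{\mathfrak P}$. If a generator of this model is not in $V$, it is a unit of $V_{\mathfrak P}$ whose inverse lies in $V$. We may replace it by that inverse. So, after replacing $R$ by a model for $V$, the ring $R_{\mathfrak p}$ is triangular.

Next apply the induction hypothesis to $R/\mathfrak p$ and the restriction of $V/\mathfrak P$ to its fraction field. Lift the generators of the resulting model to $R_{\mathfrak p}$. The lifts lie in $V$, and adjoining them does not change $R_{\mathfrak p}$. So we may assume that $R/\mathfrak p$ is triangular too.

Choose a frame $(x;y)$ of $R_{\mathfrak p}$ inside $\mathfrak p$. Choose $\sigma\in R\setminus\mathfrak p$ such that, in $R$,

$$\sigma\mathfrak p\subset(x,y),\qquad\sigma y_j^{n_j}\in(x,y_1,\dots,y_{j-1})\quad\text{for all }j.$$

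Define $a_c=1$ and $a_{j-1}=n_ja_j+1$. Put $x'=x/\sigma^{a_0}$ and $y_j'=y_j/\sigma^{a_j}$. These elements lie in $\mathfrak pR_{\mathfrak p}\subset\mathfrak P$.

Let $R'$ be the model obtained by adjoining them. In $R'$ we have $\mathfrak p\subset(x',y')$ and

$$(y_j')^{n_j}=\sigma y_j^{n_j}/\sigma^{a_{j-1}}\in(x',y_1',\dots,y_{j-1}').$$

The ideal $(x',y')$ is prime, with quotient $R/\mathfrak p$ and localization $R_{\mathfrak p}$. By Lemma 6.2, $R'$ is triangular. This proves Theorem B. ∎

## References

- [Ab] S. Abhyankar, *On the valuations centered in a local domain*, Amer. J. Math. 78 (1956).
- [Av] L. Avramov, *Flat morphisms of complete intersections*, Soviet Math. Dokl. 16 (1975).
- [BH] W. Bruns, J. Herzog, *Cohen–Macaulay Rings*, Cambridge University Press.
- [Če] K. Česnavičius, *Macaulayfication of Noetherian schemes*, Duke Math. J. 170 (2021).
- [CKR] S. D. Cutkosky, F.-V. Kuhlmann, A. Rzepka, *On the computation of Kähler differentials and characterizations of Galois extensions with independent defect*, arXiv, May 2023.
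- [CP] V. Cossart, O. Piltant, *Resolution of singularities of arithmetical threefolds*, J. Algebra 529 (2019).
- [dJ] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).
- [Fa] G. Faltings, *Über Macaulayfizierung*, Math. Ann. 238 (1978).
- [Go] R. Goward, *A simple algorithm for principalization of monomial ideals*, Trans. AMS 357 (2005).
- [Ha] C. Harris, *Monomial principalization in the singular setting*, arXiv:1310.1261.
- [Hi] H. Hironaka, *Resolution of singularities of an algebraic variety over a field of characteristic zero*, Ann. of Math. 79 (1964).
- [Hu] Y. Hu, *Introduction to universal equations and characteristic-free resolution*, arXiv:2608.10272.
- [ILO] L. Illusie, Y. Laszlo, F. Orgogozo (eds.), *Travaux de Gabber*, Astérisque 363–364 (2014).
- [Ka] T. Kawasaki, *On Macaulayfication of Noetherian schemes*, Trans. AMS 352 (2000).
- [LQ] M. Luxton, Z. Qu, *On tropical compactifications*, arXiv:0902.2009.
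- [Ma] H. Matsumura, *Commutative Ring Theory*, Cambridge University Press.
- [MB] E. MacBrough, *Normal Macaulayfication*, arXiv:2611.35647.
- [NS] J. Novacoski, M. Spivakovsky, *Reduction of local uniformization to the rank one case*, in *Valuation Theory in Interaction*, EMS, 2014.
- [P1] D. Popescu, *Valuation rings as limits of complete intersection rings*, arXiv:2004.11004.
- [P2] D. Popescu, *Extension of valuation rings as limits of complete intersection algebras*, arXiv:2609.00767.
- [Tei] B. Teissier, *Valuations, deformations, and toric geometry*, Fields Inst. Commun. 33 (2003).
- [Tem] M. Temkin, *Inseparable local uniformization*, J. Algebra 373 (2013).
- [Tev] J. Tevelev, *Compactifications of subvarieties of tori*, Amer. J. Math. 129 (2007).
- [Ti] C. Tian, *Resolution of singularities in positive characteristic: Frobenius–Hasse towers and exceptional-history descent*, arXiv:2608.20066.
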